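\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\im}{\mathbf{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Bc}{\overline{B}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Closed CR submanifolds of real hyperquadrics]{Closed CR submanifolds of real hyperquadrics in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which closed contact 3-manifolds are CR-embedded in 5-dimensional real hyperquadrics. In the sphere they are exactly the boundaries of Stein surfaces with vanishing first Chern class. More generally, every Stein domain of dimension $n\geq2$ with trivial tangent bundle is deformation equivalent to the intersection of the unit ball of $\C^{n+1}$ with a smooth algebraic hypersurface, and the boundaries of these domains are exactly the closed contact manifolds that are CR-embedded in a sphere in codimension two. We also settle the question for immersions in the 5-sphere. In split signature only the standard 3-sphere occurs.
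\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the Kerr Theorem, shear-free congruences of light rays in Minkowski spacetime correspond to 3-dimensional CR submanifolds of the real hyperquadric in $\mathbb{CP}^3$ with symmetry group $SU(2,2)$ (\cite{Pen67}). A congruence is twisting when its submanifold inherits a contact structure. The other 5-dimensional hyperquadric is the sphere $S^5$, whose CR 3-folds include the links of isolated surface singularities in $\C^3$. Porter (\cite{Por18}) asked which CR 3-folds lie in these hyperquadrics, and used moving frames to derive their local structure equations and to study the homogeneous examples. We answer the global form of the question: which closed manifolds occur, and with which contact structures?

The contact structure is the natural datum to prescribe. It is unchanged when a closed, Levi-nondegenerate submanifold is deformed, whereas a generic strictly pseudoconvex CR structure embeds in no sphere of any dimension (\cite{For86,Far88}).

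\begin{defn}\label{maindef}
Let $\Q\subset\mathbb{CP}^{n+1}$ be a real hyperquadric with contact distribution $\xi_\Q$. A contact manifold $(M,\xi)$ of dimension $2n-1\geq3$ is \emph{CR-embeddable} in $\Q$ if there is a smooth embedding $\iota:M\to\Q$ such that $\xi=\iota_*^{-1}(\xi_\Q)$ and each $\iota_*\xi_x$ is a complex subspace. If $\iota$ is only required to be an immersion, $(M,\xi)$ is \emph{CR-immersible}.
\end{defn}

When $\Q$ is the sphere, every CR submanifold of hypersurface type and codimension two arises in this way, because the Levi form is definite. Our main result is an existence theorem in all dimensions. The terminology is recalled in \S\ref{defsec}.

\begin{thm}\label{domainthm}
Let $W$ be a connected Stein domain of complex dimension $n\geq2$ whose complex tangent bundle is trivial. There is a smooth algebraic hypersurface $X\subset\C^{n+1}$, transverse to the unit sphere, whose intersection with the closed unit ball is deformation equivalent to $W$.
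\end{thm}

The theorem of Harvey and Lawson supplies the converse, and we obtain a complete classification.

\begin{thm}\label{embedthm}
A closed, connected contact manifold of dimension $2n-1\geq3$ is CR-embeddable in $S^{2n+1}$ if and only if it has a Stein filling with trivial complex tangent bundle. In particular, a closed, connected contact 3-manifold is CR-embeddable in $S^5$ if and only if it has a Stein filling with $c_1=0$.
\end{thm}

For example, Legendrian surgery on any Legendrian link in $S^3$ with zero rotation numbers gives a CR submanifold of $S^5$ (\cite{Gom98}). This includes all sufficiently negative even surgeries on any knot, and hence infinitely many hyperbolic manifolds. On the other hand, the lens space $L(5,2)$ has no tight contact structure with $c_1=0$ for either orientation (\cite[proof of Thm.~1.14]{EF17}), so it is not a CR submanifold of $S^5$.

For $n=1$, the transverse intersections of complex curves in the ball with $S^3$ are the quasipositive links, by Rudolph (\cite{Rud83}) and Boileau--Orevkov (\cite{BO01}). There the issue is knotting, while for $n\geq2$ the abstract manifold is already constrained. Without the CR condition, codimension-two contact embeddings are flexible. Kasuya (\cite{Kas16}) showed that $c_1(\xi)=0$ is necessary. Pancholi--Pandit (\cite{PP18}), building on Etnyre--Furukawa (\cite{EF17}), showed that it suffices for 3-manifolds with no 2-torsion in $H^2$. Lazarev (\cite{Laz20}) constructs contact embeddings in higher dimensions from Weinstein structures. On the holomorphic side, Hill--Nacinovich (\cite{HN05}) observed that Stein fillable contact 3-manifolds have CR embeddings in $\C^4$ and CR immersions in $\C^3$, with no requirement that the image lie in a sphere.

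Eliashberg's construction of Stein manifolds (\cite{Eli90,CE12}) attaches a handle by moving a pseudoconvex boundary. Here the boundary must stay on the round sphere, so we move the complex hypersurface instead. We extend the attaching sphere to a real-analytic Legendrian sphere $L\subset S^{2n+1}$. As in Burns--Stout (\cite{BS76}), its complexification $Y$ touches the ball only along $L$. The central step, in \S\ref{handlesec}, shows that a suitable smoothing of $X\cup Y$ draws one hemisphere of $L$ into the ball, pushes the other out, and attaches exactly the prescribed handle. Gromov's $h$-principle provides $L$, and an induction on dimension completes the proof in \S\ref{embedsec}.

Immersions obey a different rule, proved in \S\ref{immersesec}.

\begin{thm}\label{immersethm}
A closed, connected contact 3-manifold is CR-immersible in $S^5$ if and only if it is a finite cover of a Stein fillable contact manifold.
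\end{thm}

Since some Stein fillable lens spaces have overtwisted universal covers (\cite{Gom98}), there are overtwisted 3-spheres CR-immersed in $S^5$. In \S\ref{splitsec} we return to the Kerr Theorem, where the answer is as rigid as possible.

\begin{thm}\label{splitthm}
Let $\Q$ be the hyperquadric with symmetry group $SU(2,2)$. The only closed, connected contact 3-manifold that is CR-immersible in $\Q$ is the standard 3-sphere. Every such immersion is an embedding, and the corresponding congruence has exactly one ray through each point of compactified Minkowski spacetime.
\end{thm}

These theorems do not decide whether a prescribed CR structure embeds, nor do they classify embeddings up to isotopy.

\section{Stein Domains and Hypersurfaces}

\subsection{Basic Definitions, Handles}\label{defsec}

Throughout, $n\geq2$, $\im=\sqrt{-1}$, $B\subset\C^{n+1}$ is the open unit ball, $S=\partial B$, and $r=1-|Z|^2$. Complex-linear forms are evaluated on real tangent vectors, so $\dd r=2\Re\partial r$ and $\xi_S=\ker\partial r$. A vector $v$ at $Z\in S$ is \emph{inward} if $\partial r(v)$ is real and positive. These vectors form a convex set containing $-Z$.

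A \emph{Stein domain} is a compact complex manifold $W$ with a strictly plurisubharmonic function $\varphi$ whose maximal level set is regular and equal to $\partial W$. It is a \emph{Stein filling} of its contact boundary. A generic $\varphi$ defines a Weinstein structure, and a \emph{deformation equivalence} is a diffeomorphism matching these structures up to Weinstein homotopy. Members of a smooth family of Stein domains are deformation equivalent. By Gray's theorem, deformation equivalent domains have contactomorphic boundaries.

A \emph{framing} of $W$ is a homotopy class of trivializations of $TW\oplus\C$. If $\dim_\C W=n$, then $W$ has the homotopy type of an $n$-complex. Hence a framing exists if and only if $TW$ is trivial, and for $n=2$ this means $c_1(W)=0$. We use three standard facts.

\begin{enumerate}[(F1)]
\item Up to deformation, a connected $W$ is obtained from a connected \emph{subcritical} domain $W_0$, one whose critical points have index $<n$, by attaching Weinstein $n$-handles along disjoint Legendrian spheres. Each handle is a neighborhood of the zero section in the cotangent bundle of its core disc. The result depends only on the union $D$ of the cores and the Legendrian isotopy class of $\partial D\to\partial W_0$. Passing critical points of index $n$ attaches such handles, with the stable discs as cores (\cite[Ch.~11--13]{CE12}).

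\item A connected subcritical domain is deformation equivalent to the \emph{stabilization} $\{\varphi+|\zeta|^2\leq0\}\subset V\times\C$ of a connected Stein domain $V=\{\varphi\leq0\}$ of dimension $n-1$ (\cite{Cie02}, \cite[\S14.4]{CE12}). For $n=2$ it is determined by its first Betti number $g$, so $V$ can be any disc with $g$ holes (\cite{Gom98}).

\item Let $P$ be an $n$-manifold and $U\subset S$ an open set. A map $P\to U$ covered by a complex-linear isomorphism $TP\otimes\C\to\xi_S$ is homotopic, together with that isomorphism, to a Legendrian immersion and its differential. The homotopy can be fixed on a closed set near which the data already come from a Legendrian immersion (Gromov; see \cite[\S16.1]{EM02}).
\end{enumerate}

\begin{lem}\label{chartlem}
Let $L$ be a closed, smooth Legendrian submanifold of a manifold with a real-analytic contact form. There is a real-analytic contact chart, defined near the zero section of the 1-jet space $J^1N$ of a real-analytic manifold $N$, in which $L$ is the 1-jet graph of a smooth function. In particular, $L$ is Legendrian isotopic to a real-analytic submanifold.
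\end{lem}

\begin{proof}
Take a smooth contact chart in which $L$ is the zero section, and approximate it by a real-analytic map. The pulled-back contact form is real-analytic and close to the standard one. Gray's flow for the segment joining these forms is real-analytic and close to the identity. It corrects the approximation to a contact chart on a slightly smaller neighborhood. In this chart $L$ is $C^1$-close to the zero section, so it is a 1-jet graph. For the last assertion, approximate the function.
\end{proof}

\subsection{Admissible Hypersurfaces}

Let $F$ be holomorphic near $\Bc$. We call $X=\{F=0\}$ \emph{admissible} if $\dd F\neq0$ on $X$ and $X$ is transverse to $S$. Write
\begin{align*}
&W_X=X\cap\Bc, &M_X=X\cap S, &&E_X=\Bc\setminus X.
\end{align*}
Then $(W_X,-r)$ is a Stein domain, and its boundary $M_X$ is CR-embedded in $S$.

Choose a vector field $\nu$ on $\Bc$ that nowhere points out of the ball and has $\Re\dd F(\nu)>0$ along $W_X$. It determines a framing
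\begin{align*}
&\tau_X:TW_X\oplus\C\to\C^{n+1}, &(v,c)\mapsto v+c\nu.
\end{align*}
Its flow for a short time gives the \emph{push-off} $p_X:W_X\to E_X$. The permitted fields $\nu$ form a convex set, so both are well defined up to homotopy.

\begin{lem}\label{connlem}
The pair $(E_X,S\setminus M_X)$ is $n$-connected.
\end{lem}

\begin{proof}
Perturb $r$ slightly in the interior so that $r|_X$ is Morse and the maximum of $r$ lies off $X$. As $-r$ is strictly plurisubharmonic, every critical point of $r|_X$ has index $k\geq n$. When $c$ passes its value, $\{r\leq c\}\setminus X$ changes by a cell of dimension $k+1$ (\cite[Prop.~6.2.1]{GS99}). The maximum contributes a cell of dimension $2n+2$. Thus only cells of dimension greater than $n$ are added to $S\setminus M_X$.
\end{proof}

\section{Attaching Handles Inside the Ball}\label{handlesec}

\subsection{Attaching Data}\label{datasec}

\begin{defn}\label{datadef}
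An \emph{attaching datum} for an admissible hypersurface $X=\{F=0\}$ consists of a real-analytic Legendrian submanifold $L\subset S$, which is a finite disjoint union of $n$-spheres, and a real-analytic function $f:L\to\R$ such that:
\begin{enumerate}
\item $0$ is a regular value of $f$, the set $D=\{f\geq0\}$ consists of one disc in each sphere, and the only critical point of $f$ on each disc is a nondegenerate maximum;
\item $F|_L=\beta f$, where $\beta$ is nowhere zero on $L$ and $\Re\beta>0$ on $\Lambda=\partial D$.
\end{enumerate}
\end{defn}

Thus $\Lambda=L\cap X$ is a Legendrian link in $M_X$. Let $W^+$ be the abstract domain obtained by attaching handles to $W_X$ along $\Lambda$ with cores $D$. It retracts onto $K=W_X\cup D$, which is also a subset of $\Bc$. This gives two further structures.

Along $\Lambda$, let $a$ be a vector field tangent to $L$ and pointing into $D$, and let $m$ be an inward vector field tangent to $X$. Extend $m$ to an inward field along $D$. By (2), we can take $\nu$ tangent to $L$ and equal to $a$ along $\Lambda$. Its flow pushes $K$ off $X$, extending $p_X$ to a map
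\[
p_L:K\to E_X.
\]

The bundle $TW^+|_K$ is obtained by gluing $TW_X$ to $TD\otimes\C$, using the identity on $T\Lambda$ and matching $m$ with $-a$. Trivialize its sum with $\C$ by $\tau_X$ over $W_X$, and by $(v,c)\mapsto v+cm$ over $D$. Along $\Lambda$, these trivializations send the matched vector and the generator of $\C$ to the pairs
\begin{align}\label{quarter}
(m,a)\qquad\text{and}\qquad(-a,m),
\end{align}
respectively. Join them by the quarter-turn in the real plane spanned by $a$ and $m$. The result is a framing $\tau_L$ of $W^+$.

\begin{prop}\label{handleprop}
For every attaching datum there are an admissible hypersurface $X'$ and a deformation equivalence $W^+\to W_{X'}$ carrying $\tau_L$ to $\tau_{X'}$. If $p_L$ is null-homotopic, so is $p_{X'}$.
\end{prop}

The simplest case is $X=\{Z_3=0\}\subset\C^3$ with $L=S\cap\R^3$ and $f=Z_3$. Here $X'=\{Z_3(1-Z_1^2-Z_2^2-Z_3^2)=\eps\}$, and $W_{X'}$ is the cotangent disc bundle of $S^2$. The rest of this section proves the proposition.

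\subsection{Adapted Coordinates}

A Legendrian submanifold of $S$ is totally real. The complexification $Y$ of $L$ is therefore a complex hypersurface near $L$, with $TY=\xi_S$ along $L$. Complexify local real-analytic coordinates $x$ on $L$ to coordinates $z=x+\im y$ on $Y$. The function $r|_Y$ and its differential vanish along $L$, and $-r|_Y$ is strictly plurisubharmonic, so
\begin{align}\label{ronY}
r|_Y=-y^tA(x)y+O(|y|^3)
\end{align}
with $A(x)$ positive definite. Consequently $Y$ defines a closed submanifold of a slightly larger ball $B'$, and $Y\cap\Bc=L$. Shrinking $B'$ makes $Y$ as thin as we wish. We may thus assume that $X$ is smooth in $B'$, that $f$ and $\beta\neq0$ extend holomorphically to $Y$, and that $X$ is transverse to $Y$ with $X\cap Y=\{f=0\}$.

Let $G\in\mathcal{O}(B')$ generate the ideal of $Y$. Along $L$ we have $\dd G=2\gamma\,\partial r$ with $\gamma$ nowhere zero. Choose a branch of $\log G$ on $B$. The limit of $\log G-\log r$ from inward directions defines $\log\gamma$ on $L$. Each sphere of $L$ is simply connected and contains one component of $\Lambda$, so $\beta$ has a logarithm on $L$ satisfying
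\begin{align}\label{branch}
|\Im\log\beta|<\pi/2\quad\text{on }\Lambda.
\end{align}
After shrinking $B'$, extend $-\log\gamma-\log\beta$ holomorphically to $Y$, and then to $h\in\mathcal{O}(B')$ by Cartan's Theorem B. Replace $G$ by $G\exp h$ and $\log G$ by $\log G+h$. Now
\begin{align}\label{normalG}
&\beta\,\dd G=2\partial r\ \text{ along }L, &\log G-\log r\to-\log\beta\ \text{ from inward directions}.
\end{align}
We will take $X'=X_\eps$ for small $\eps>0$, where
\begin{align*}
&H=FG, &X_\eps=\{H-\eps=0\}.
\end{align*}

Because $X$ and $Y$ are transverse, $v\mapsto\dd G(v)|_Y$ maps the coherent sheaf of vector fields tangent to $X$ onto $\mathcal{O}_Y$. Theorem B gives a holomorphic vector field on $B'$ that is tangent to $X$ and has $\dd G(v)=1$ on $Y$. Its flow identifies a neighborhood of $L$ with a neighborhood of $L\times\{0\}$ in $Y\times\C$, in which $X=\{f(z)=0\}$. The function $w=H/f(z)$ is holomorphic and vanishes simply on $Y$, so we may use it as the second coordinate. By \eqref{normalG},
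\begin{align}\label{coords}
&X_\eps=\{f(z)w=\eps\}, &\dd w=2\partial r\ \text{ along }L.
\end{align}

The antiholomorphic involution $\sigma(z,w)=(\overline{z},\overline{w})$ is defined near $L$ and preserves $X_\eps$. It need not preserve $r$, so we deform $r$. Let $d$ be the distance to $L$. By \eqref{coords}, $r\circ\sigma-r$ is $O(d^2)$ and its gradient is $O(d)$. For any $\kappa>0$, a slowly varying function of $\log d$ gives a smooth cutoff $0\leq\chi\leq1$, equal to $1$ near $L$ and supported in $\{d<\kappa\}$, with $|\nabla\chi|\leq\kappa/d$ and $|\nabla^2\chi|\leq\kappa/d^2$. Set
\begin{align*}
&r_t=r+\tfrac{t}{2}\chi\,(r\circ\sigma-r), &\Omega_t=\{r_t\geq0\}, &&0\leq t\leq1.
\end{align*}
The complex Hessian of $r_t$ differs by $O(\kappa)$ from a convex combination of those of $r$ and $r\circ\sigma$, and $r_t\to r$ in $C^1$ as $\kappa\to0$. Fix $\kappa$ so small that each $-r_t$ is strictly plurisubharmonic, each $\Omega_t\subset B'$ is a star-shaped ball with regular boundary, and $X$ is transverse to $\partial\Omega_t$. Both $r$ and $r\circ\sigma$ are negative on $Y\setminus L$, so $Y\cap\Omega_t=L$. In particular $\log G$ continues along rays to the interior of $\Omega_t$. Finally, $r_1\circ\sigma=r_1$ near $L$.

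From \eqref{ronY} and \eqref{coords} we have, near $L$ and uniformly in $t$,
\begin{equation}\label{taylor}
\begin{gathered}
r_t(z,w)=r_t(z,0)+\Re w+O\big(|w|(|y|+|w|)\big),\\
\frac{\partial r_t}{\partial w}=\frac12+O(|y|+|w|),\qquad
\frac{\partial r_t}{\partial z_j}=\im(Ay)_j+O(|y|^2+|w|).
\end{gathered}
\end{equation}

\subsection{Critical Points}

Take $\delta>0$ so small that neither $r_t$ nor $r_t|_X$ has a critical point in $\{0\leq r_t\leq\delta\}$, for any $t$. Two more smallness conditions on $\delta$, independent of $\eps$, are imposed in \S\ref{coresec}.

\begin{lem}\label{critlem}
For all small $\eps>0$ and all $t$, the hypersurface $X_\eps$ is smooth in $\Omega_t$. In $\{0\leq r_t\leq\delta\}$, the function $-r_t|_{X_\eps}$ has exactly one critical point for each component of $D$. These points are nondegenerate of index $n$, and $0<r_t<\delta$ at each of them.
\end{lem}

\begin{proof}
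Consider a sequence of points of $X_\eps\cap\Omega_t$ with $\eps\to0$, where $t$ converges and the points converge to $p$. Either $p\in X\setminus Y$ or $p\in L$. In the first case $X_\eps\to X$ smoothly near $p$. In the second, $\partial H/\partial w=f\neq0$ on $X_\eps$. This proves smoothness. Now suppose that the points are critical for $r_t|_{X_\eps}$, with $0\leq r_t\leq\delta$. The choice of $\delta$ forces $p\in L$.

Suppose first that $p\in\Lambda$. Choose coordinates with $z_n=f$, so that $X_\eps=\{z_nw=\eps\}$. The critical point equations are
\begin{align}\label{criteq}
&\frac{\partial r_t}{\partial z_j}=0\quad(j<n), &w\frac{\partial r_t}{\partial w}=z_n\frac{\partial r_t}{\partial z_n}.
\end{align}
The first $n-1$ equations give $(Ay)_j=O(|y|^2+|w|)$ for $j<n$. Applying $A^{-1}$, we find
\begin{align*}
&|y|=O(|y_n|+|w|), &(Ay)_n=by_n+O(y_n^2+|w|), &&b=1/(A^{-1})_{nn}>0.
\end{align*}
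Since $z_n\to0$, the last equation of \eqref{criteq} becomes $w=(2\im b+o(1))z_ny_n$. Hence $y_n\neq0$ and
\[
\eps=(2\im b+o(1))\,z_n^2\,y_n.
\]
Put $\theta=\arg z_n$. As $\eps$ is positive, $\im\exp(2\im\theta)\operatorname{sgn}(\sin\theta)\to1$. Taking real parts gives
\[
-2|\sin\theta|\cos\theta\to1.
\]
But $r_t(z,w)\geq0\geq r_t(z,0)$, so \eqref{taylor} and $w=\eps/z_n$ imply $\cos\theta=\Re w/|w|\geq-o(1)$. This is a contradiction.

Therefore $p\in L\setminus\Lambda$. Near $p$, the hypersurface $X_\eps$ is the graph $w=\eps/f(z)$, and $r_t(z,\eps/f(z))$ is smooth in $(z,\eps,t)$ up to $\eps=0$. Its Hessian in $y$ is negative definite. The implicit function theorem solves the critical point equations in $y$ by a unique smooth $y=y(x,\eps,t)$, which vanishes at $\eps=0$. By \eqref{taylor}, substituting this solution leaves
\[
\eps\Big(\frac{1}{f(x)}+\eps\,g(x,\eps,t)\Big)
\]
with $g$ smooth. A sequence of critical points with nonnegative values thus requires $f(p)>0$ and $\dd f(p)=0$. So $p$ is one of the maxima of $f$ on $D$.

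Conversely, near each such maximum the displayed function has exactly one critical point. It is a nondegenerate minimum with small positive value. Thus $-r_t|_{X_\eps}$ has $n$ negative and $n$ positive directions there.
\end{proof}

By the lemma, $X_\eps$ is transverse to every $\partial\Omega_t$. It is therefore admissible, and the domains $X_\eps\cap\Omega_t$ form a smooth family of Stein domains. Their framings and push-offs vary continuously with $t$. It remains to prove the assertions of Proposition \ref{handleprop} for $X_\eps\cap\Omega_1$.

\subsection{The Core Discs}\label{coresec}

Write $u$ for a real value of $w$, and let
\[
R=\{(x,u):x\in L,\ 0\leq u\leq2\delta\}.
\]
This is a totally real $(n+1)$-manifold fixed by $\sigma$. Require $\delta$ to be so small that $r_1$ is $\sigma$-invariant near $R$ and $\partial r_1/\partial u>1/2$ on $R$. For $0\leq c\leq\delta$, the set $L_c=R\cap\{r_1=c\}$ is a graph $u=u_c(x)$ over $L$. It is Legendrian in $\{r_1=c\}$, because $\sigma$ reverses the contact form $\Im\partial r_1$.

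For small $\eps$, the set $D_\eps=\{fu_\delta\geq\eps\}\subset L$ is $D$ with a thin collar removed. Consider
\[
\Delta=\{(x,\eps/f(x)):x\in D_\eps\}\subset X_\eps\cap R.
\]
On $\Delta$ we have $0<r_1\leq\delta$, with equality exactly on $\partial\Delta$. Near $\Delta$, the map $\sigma$ is an isometry of the K\"ahler metric on $X_\eps$ with potential $-r_1$. Hence the gradient of $r_1|_{X_\eps}$ is tangent to $\Delta$. The minimum of $r_1$ on each component of $\Delta$ is then a critical point on $X_\eps$, and by Lemma \ref{critlem} there are no others in $\{0\leq r_1\leq\delta\}$. So the components of $\Delta$ are the stable discs of these points. By (F1), $X_\eps\cap\Omega_1$ is obtained from
\[
W_{\mathrm{in}}=X_\eps\cap\{r_1\geq\delta\}
\]
by attaching handles with cores $\Delta$.

To identify the attaching link, we use a path of triples, each consisting of a ball, a defining function of a hypersurface, and Legendrian discs in the boundary of the ball:
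\begin{enumerate}[(a)]
\item $\big(\Omega_t,\ F,\ D\big)$ for $0\leq t\leq1$;
\item $\big(\{r_1\geq c\},\ F,\ L_c\cap\{f\geq0\}\big)$ for $0\leq c\leq\delta$;
\item $\big(\{r_1\geq\delta\},\ F\exp(s\log G),\ L_\delta\cap\{f\geq0\}\big)$ for $0\leq s\leq1$;
\item $\big(\{r_1\geq\delta\},\ H-\eps',\ L_\delta\cap\{H\geq\eps'\}\big)$ for $0\leq\eps'\leq\eps$.
\end{enumerate}
Throughout the path, the hypersurface is smooth and transverse to the boundary. In (d) this holds for small $\eps$ because $Y$ misses $\{r_1\geq\delta\}$. The boundaries of the discs form a Legendrian link at every stage. The path begins with $(W_X,\Lambda)$ and ends with $(W_{\mathrm{in}},\partial\Delta)$, and projection in the $u$-direction identifies the final discs with $\Delta$, fixing their boundary. By Gray's theorem and (F1), $X_\eps\cap\Omega_1$ is deformation equivalent to $W^+$.

The constructions of \S\ref{datasec} apply along the whole path, provided the derivative of the defining function on $a$ keeps a positive real part. This is clear in (a) and (d). In (b) and (c), as $\delta\to0$, the argument of that derivative tends uniformly to $(1-s)\Im\log\beta$, by \eqref{normalG}; here $s=0$ in (b). By \eqref{branch}, the condition holds for small $\delta$. We may therefore compute $\tau_L$ and $p_L$ from the final triple.

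Let $\Delta^s\subset R$ be the graph of $(1-s)u_\delta+s\eps/f$ over $D_\eps$. These discs have a common boundary and move from the final discs $\Delta^0$ to $\Delta^1=\Delta$. The isomorphisms
\begin{align*}
&(T\Delta^s\otimes\C)\oplus\C\to\C^{n+1}, &(v,c)\mapsto v+c\,\partial_u,
\end{align*}
represent the disc part of $\tau_L$ at $s=0$, since $\partial_u$ is inward. They represent $\tau_{X_\eps}$ at $s=1$, since $\dd H(\partial_u)=f>0$. Along the boundary take $m$ tangent to $\Delta$. Both this homotopy and the quarter-turn \eqref{quarter} pass through equally oriented frames of the real plane $TR/T\partial\Delta$ whose first vector lies in the sector spanned by $-a$ and $m$. Such frames form a contractible set. Hence $\tau_L=\tau_{X_\eps}$.

Finally, push $W_{\mathrm{in}}\cup\Delta$ off $X_\eps$ by a field tangent to $R$ and $L_\delta$. The image of $\Delta$ lies in $R\cap\{H>\eps,\ r_1\leq\delta\}$. Increasing $u$ slides it into $\Delta^0$ without meeting $X_\eps$. The resulting map is $p_L$ for the final triple, followed by the inclusion of $\{r_1\geq\delta\}\setminus X_\eps$ in $\Omega_1\setminus X_\eps$. As $X_\eps\cap\Omega_1$ retracts onto $W_{\mathrm{in}}\cup\Delta$, its push-off is null-homotopic if $p_L$ is. This proves Proposition \ref{handleprop}.\qed

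\section{Classification: Definite Case}

\subsection{Existence of Attaching Data}

\begin{lem}\label{datalem}
Let $X$ be admissible with $p_X$ null-homotopic. Let $W^+$ be obtained from $W_X$ by attaching $n$-handles with cores $D$ along a Legendrian link $\Lambda$, and let $\tau$ be a framing of $W^+$ extending $\tau_X$. After a Legendrian isotopy of $\Lambda$, these handles come from an attaching datum with $\tau_L=\tau$ and $p_L$ null-homotopic.
\end{lem}

\begin{proof}
By Lemma \ref{chartlem}, we may assume that $\Lambda\subset M_X$ is real-analytic.

\emph{Collars.} Consider the contact vector field on $S$ with Hamiltonian $\Im(\exp(-\im\theta)F)$. Along the zero set of its Hamiltonian, it is tangent to that set and to $\xi_S$. Along $M_X$ it is nonzero and symplectically orthogonal to $\xi_S\cap\ker\dd F$, so $\exp(-\im\theta)\dd F$ is real and nonzero on it. Choose the sign of the field so that this value is positive. Flowing $\Lambda$ gives Legendrian collars
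\[
c_\theta:\Lambda\times[0,\eta]\to S,\qquad0\leq\theta\leq\pi,
\]
that meet $M_X$ only in $\Lambda$. The collars $c_0$ and $c_\pi$ fit together smoothly. On their union $F$ is real, with a simple zero along $\Lambda$.

\emph{Formal extension.} A null-homotopy of $p_X$ extends it to the cone on $W_X$. It therefore extends $p_X$ to a null-homotopic map $p:W_X\cup D\to E_X$. We may take $p|_\Lambda=c_0(\cdot,\eta)$, and by Lemma \ref{connlem} we may assume $p(D)\subset S\setminus M_X$. Inserting the collar $c_0$ gives a map $j:D\to S$ that sends the interior into $S\setminus M_X$ and whose push-off represents $p$.

Represent $\tau$ by $\tau_X$ on $W_X$, followed by the quarter-turn \eqref{quarter}, and by $(v,c)\mapsto\dd j(v)-cj$ on the collar of $D$; here $m$ is joined to $-j$ through inward vectors. Over $D$, the image of $(0,1)$ is a map to $\C^{n+1}\setminus\{0\}$. Since $n<2n+1$, it is homotopic to $-j$ relative to the collar. Lift this homotopy to $\tau$, and project the image of $TD\otimes\C$ to $\xi_S$ along $j$. We obtain an isomorphism $TD\otimes\C\to j^*\xi_S$ that extends the differential on the collar and represents $\tau$.

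The family $c_\theta$ shows that $c_\pi$ and its differential also extend, as such formal data, over a second copy of $D$ with interior in $S\setminus M_X$.

\emph{Legendrian embedding.} Apply (F3) to both copies, with $U=S\setminus M_X$ and relative to smaller collars. This gives a Legendrian immersion of the double of $D$ that meets $M_X$ only in $\Lambda$. Locally it is a 1-jet graph, and adding cut-off affine functions moves a given point in all $2n+1$ directions. Since $2n<2n+1$, Sard's theorem removes all double points by a small perturbation away from $\Lambda$. We now have a smooth $L$ with all the required properties except real-analyticity.

\emph{Approximation.} In the chart of Lemma \ref{chartlem}, $L$ is the 1-jet graph of a smooth function $\phi$ on $N$. The link $\Lambda$ projects to a separating real-analytic hypersurface $\Gamma\subset N$, along which the 1-jet of $\phi$ is real-analytic. The real-analytic Theorem B (\cite{Car57}) gives a real-analytic defining function $f$ of $\Gamma$, and a real-analytic $\phi_0$ with the same 1-jet as $\phi$ along $\Gamma$. Multiplying $f$ by a nowhere zero real-analytic function, we can approximate any smooth defining function of $\Gamma$. So we may assume Definition \ref{datadef}(1).

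Write $\phi=\phi_0+f^2\psi$ with $\psi$ smooth, and replace $\psi$ by a close real-analytic approximation. The new Legendrian submanifold is real-analytic and still contains $\Lambda$. The quotient $F/f$ changes uniformly little, so Definition \ref{datadef}(2) holds. The classes of $\tau_L$ and $p_L$ are unchanged.
\end{proof}

\subsection{Embeddings}\label{embedsec}

We prove the following statement by induction on $n\geq2$.

\begin{prop}\label{inductprop}
For every connected Stein domain $W$ of dimension $n$ with a framing $\tau$, there are an admissible $X\subset\C^{n+1}$ with $p_X$ null-homotopic and a deformation equivalence $W\to W_X$ carrying $\tau$ to $\tau_X$.
\end{prop}

\begin{proof}
By (F1), Lemma \ref{datalem} and Proposition \ref{handleprop}, it suffices in each dimension to treat subcritical $W$.

Let $n=2$ and $g=b_1(W)$. Choose distinct points $a_1,\dots,a_g$ of the unit disc, and put
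\begin{align*}
&P(z)=\prod_{j=1}^g(z-a_j), &F=\eps-Z_3P(Z_1), &&\varphi(z)=|z|^2+\frac{\eps^2}{|P(z)|^2}-1.
\end{align*}
For small $\eps>0$, the set $\{\varphi\leq0\}$ is a disc with $g$ holes and regular boundary. So $X=\{F=0\}$ is admissible, and the coordinates $(z,\zeta)=(Z_1,Z_2)$ identify $W_X$ with $\{\varphi+|\zeta|^2\leq0\}$. By (F2) it is deformation equivalent to $W$. Scaling $Z_3$ down to zero moves $W_X$ through $\Bc\cap\{F>0\}$ into the contractible set $\Bc\cap\{Z_3=0\}\subset E_X$. Hence $p_X$ is null-homotopic.

It remains to adjust the framing. Since $W_X$ retracts onto a graph, two framings differ by the class of their determinant in $H^1(W_X;\mathbb{Z})$. Every class is represented by some $k(z)=\prod(z-a_j)^{m_j}$ with $m_j\in\mathbb{Z}$. The domains
\[
\{\varphi(z)+|k(z)|^{-2t}|\zeta|^2\leq0\}\subset\C^2,\qquad0\leq t\leq1,
\]
have strictly plurisubharmonic defining functions. The map $(z,\zeta)\mapsto(z,k(z)\zeta)$ is a biholomorphism from the first to the last, with Jacobian $k$. Following it by the deformation back to $t=0$ gives a self-equivalence of $W_X$ that changes the coordinate framing by the class of $k$. Self-equivalences thus act transitively on framings, and we can match $\tau$ with $\tau_X$.

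Now let $n\geq3$. By (F2), $W$ is the stabilization of a domain $V$ of dimension $n-1$. As $V$ has the homotopy type of an $(n-1)$-complex, we can deform $\tau$ so that it sends $\partial_\zeta$ to a constant vector. Thus $\tau$ is induced by a framing of $V$. By induction, this framed domain is realized by an admissible $X_0\subset\C^n$ with null-homotopic push-off.

Take $X=X_0\times\C$. It is admissible, and $W_X$ is the stabilization of $W_{X_0}$ with the induced framing. Since $W_X$ retracts onto $W_{X_0}\times\{0\}$ and $E_{X_0}\times\{0\}\subset E_X$, the map $p_X$ is null-homotopic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{domainthm}]
Take $X=\{F=0\}$ from Proposition \ref{inductprop}. Approximate $F$ near $\Bc$ by a polynomial, and subtract a small regular value of that polynomial. The new zero set is a smooth algebraic hypersurface. Admissibility is an open condition, so linear interpolation joins its intersection with $\Bc$ to $W_X$ through Stein domains.
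\end{proof}

\begin{proof}[Proof of Theorem \ref{embedthm}]
Sufficiency follows from Theorem \ref{domainthm}. Conversely, let $M\subset S$ be CR-embedded. By Harvey--Lawson, $M$ bounds a complex hypersurface $V\subset B$ with finitely many singular points, which is a smooth manifold with boundary near $M$. This is \cite[Thm.~10.4]{HL75}, in the form given in \cite{HL00} for $M$ contained in a strictly pseudoconvex boundary.

Since $\partial r|_{TM}\neq0$, the variety $V$ is transverse to $S$. For $s<1$ close to $1$, Gray's theorem identifies $M$ with the contact manifold $V\cap\{|Z|=s\}$. Let $F\in\mathcal{O}(B)$ generate the ideal of $V$, and let $c$ be a small regular value. Then $\{F=c,\ |Z|\leq s\}$ is a Stein filling of $M$, again by Gray's theorem. It is framed by $\dd F$, so its tangent bundle is trivial.
\end{proof}

\subsection{Immersions}\label{immersesec}

The next estimate is of the kind introduced by Donaldson (\cite{Don96}), extended to real submanifolds by Mohsen (\cite{Moh19}), and applied to Stein domains by Giroux--Pardon (\cite{GP17}). The case we need has a short proof by the local lemma of Erd\H{o}s and Lov\'asz (\cite{EL75}). That lemma concerns finitely many events of probability at most $\varpi$, each independent of the family of all but at most $N\geq1$ of the others. If $4\varpi N\leq1$, then with positive probability none of them occurs.

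\begin{lem}\label{peaklem}
Let $\rho$ be strictly plurisubharmonic on a Stein surface, with $\{\rho\leq0\}$ compact and $M=\{\rho=0\}$ regular. Write $\|\Phi\|=|\Phi|\exp(-k\rho/2)$. There are constants $c,C>0$ such that, for all large $k$, some holomorphic map $\Phi$ from a neighborhood of $\{\rho\leq0\}$ to $\C^2$ satisfies
\[
c\leq\|\Phi\|\leq C,\qquad\big|\dd\|\Phi\|^2\big|\leq C\sqrt{k}
\]
within distance $c/\sqrt{k}$ of $M$.
\end{lem}

\begin{proof}
Let $d$ be distance multiplied by $\sqrt{k}$. Constants below are independent of $k$. In a chart centered at $p\in M$, there is a holomorphic quadratic polynomial $P_p$ with $\rho-\Re P_p$ comparable to $|z|^2$. Cut off $\exp(kP_p/2)$ at a fixed radius and correct it by H\"ormander's estimate with weight $k\rho$. The correction is exponentially small in $k$. We obtain holomorphic functions $s_p$ with $\|s_p\|\leq C\exp(-c\,d(p,\cdot)^2)$ on a fixed neighborhood of $\{\rho\leq0\}$, and $\|s_p\|\geq c$ where $d(p,\cdot)\leq3$.

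Let $p$ range over a maximal 1-separated subset of $M$. Put $\Phi=\sum a_ps_p$, with the $a_p$ independent and uniform in the unit ball of $\C^2$. Every outcome has $\|\Phi\|\leq C$. Cauchy's estimates for $\Phi\exp(-kP_p/2)$ give the derivative bound.

For $q$ in the separated set, let $\Phi^q$ be the sum over $d(p,q)\leq T$, and let $M_q=M\cap\{d(q,\cdot)\leq1\}$. On $M_q$ we have $\|\Phi-\Phi^q\|\leq C\exp(-cT^2)$. Consider the event that $\|\Phi^q\|\leq\eta$ somewhere on $M_q$. With the other coefficients fixed, $\Phi^q/s_q=a_q+g$, where $g$ is uniformly Lipschitz for $d$ by Cauchy's estimates. The event requires $-a_q$ to lie within $C\eta$ of $g(M_q)$. That neighborhood is covered by $C\eta^{-3}$ balls of radius $C\eta$ in $\R^4$, so the probability is at most $C\eta$.

The event is independent of those centered farther than $2T$ from $q$, which leaves at most $CT^3$ others. Take $\eta=T^{-4}$ with $T$ large. The local lemma gives an outcome with $\|\Phi\|\geq\eta/2$ on $M$. The derivative bound extends a lower bound to the stated neighborhood.
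\end{proof}

\begin{proof}[Proof of Theorem \ref{immersethm}]
Immersions lift to finite covers, so for sufficiency we may assume $M$ is Stein fillable. After shrinking the filling slightly, Lemma \ref{peaklem} applies. Regard $\Phi$ as a map to $\C^3$, and add a very small generic linear function of an affine embedding of the surface. The $3\times2$ matrices of rank less than two have codimension two, so $\Phi$ is now an immersion outside a discrete set. After multiplication by a constant near $1$, the level $|\Phi|=1$ misses that set.

In the neighborhood given by the lemma, $\rho_k=k^{-1}\log|\Phi|^2$ is plurisubharmonic and satisfies
\begin{align*}
&\rho_k=\rho+O(k^{-1}), &\dd\rho_k=\dd\rho+O(k^{-1/2}).
\end{align*}
For large $k$, the zero sets of $(1-t)\rho+t\rho_k$ there are regular graphs over $M$. They are strictly pseudoconvex for $t<1$. The last one is CR-immersed in $S^5$ by $\Phi$, so it is strictly pseudoconvex too. Gray's theorem identifies it with $M$.

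Conversely, let $\iota:M\to S^5$ be a CR immersion. Locally, a linear projection identifies its image with the graph of a CR function over a strictly pseudoconvex hypersurface of $\C^2$. Lewy's theorem extends each graph uniquely to the pseudoconvex side. By uniqueness, these pieces form a complex collar with boundary $M$, to which $\iota$ extends as a holomorphic immersion. The strictly plurisubharmonic function $|\iota|^2-1$ is a defining function of its boundary.

For $s$ near $1$, the part $U=\{s<|\iota|<1\}$ of the collar therefore maps properly to the shell $\{s<|Z|<1\}$. Its image is an analytic surface. By Rothstein's theorem, an analytic subset of a spherical shell of pure dimension at least two extends to the ball (\cite[Ch.~4]{Chi89}). Let $\widetilde V$ be the normalization of this extension. Over the shell, the lift $U\to\widetilde V$ is a proper local biholomorphism, hence a finite covering.

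A level set of $|\iota|$, which is contactomorphic to $M$, thus finitely covers the boundary of a compact strictly pseudoconvex domain in a resolution of $\widetilde V$. By Bogomolov--de Oliveira (\cite{BdO97}), the contact boundary of such a complex surface is Stein fillable.
\end{proof}

\section{Classification: Split Case}\label{splitsec}

We prove Theorem \ref{splitthm}. Write
\[
\Q=\{[a,b]\in\mathbb{P}(\C^2\oplus\C^2):|a|^2-|b|^2=0\}.
\]
The projective lines in $\Q$ are the graphs $\ell_U=\{b=Ua\}$ with $U\in U(2)$. The group $U(2)$ is compactified Minkowski spacetime, and $[a,b]$ represents the light ray $\{U:Ua=b\}$. At $[a,b]$ the contact distribution is $a^\perp\oplus b^\perp$. Its Levi form is positive on the first summand and negative on the second.

Let $\iota:M\to\Q$ be a CR immersion of a closed, connected contact 3-manifold. The Levi form is nonzero on $\iota_*\xi$. After exchanging the two factors if necessary, it is positive there. Hence $\iota_*\xi$ meets $b^\perp$ trivially, and $[a]:M\to\mathbb{CP}^1$ is a submersion. So $M$ is a circle bundle over $S^2$.

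Consider the incidence manifold
\[
I=\{(x,U)\in M\times U(2):\iota(x)\in\ell_U\},
\]
which is a circle bundle over $M$. The kernel of the differential of $I\to U(2)$ is identified with $\iota_*TM\cap T\ell_U$. The complex line $T\ell_U\subset\xi_\Q$ is null, whereas $\iota_*TM\cap\xi_\Q$ is positive. The kernel is therefore zero. As $I$ is a closed, connected 4-manifold, $I\to U(2)$ is a covering.

A fiber of $I\to M$ maps onto a coset of the stabilizer of a vector. The determinant has degree $\pm1$ on this circle, so it generates $\pi_1U(2)=\mathbb{Z}$. The covering is thus surjective on fundamental groups, and is a diffeomorphism. This says that exactly one ray of the congruence passes through each point of $U(2)$. Since every point of $\Q$ lies on some $\ell_U$, it also shows that $\iota$ is injective. Moreover, $\pi_1M$ is the quotient of $\pi_1I$ by the class of a fiber, so it is trivial. A simply connected circle bundle over $S^2$ is $S^3$.

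It remains to identify the contact structure. Fix $x\in M$, and choose affine coordinates centered at $\iota(x)$ in which $\Q=\{\Re w=|z_1|^2-|z_2|^2\}$, with the right side positive on $\iota_*\xi_x$. The projective plane $\{w=0\}$ meets $\Q$ in the union of the lines through $\iota(x)$. By what we have just proved, it meets $\iota(M)$ only at $\iota(x)$.

Near $x$, the set $\{\Im w=0\}\subset M$ is a surface tangent to $\xi_x$, and $\Re w\geq0$ on it. Hence the projective plane $\{w=-\eps\}$ misses $\iota(M)$ for small $\eps>0$: near $x$ by this inequality, and elsewhere by compactness. Thus $M$ is a strictly pseudoconvex CR submanifold of $\C^3$. It bounds a normal Stein space (\cite[Thm.~10.4$'$]{HL00}), so its contact structure is Stein fillable (\cite{BdO97}). Fillable structures are tight by Eliashberg and Gromov, and the tight structure on $S^3$ is unique by Eliashberg (see \cite{Gei08}). So $(M,\xi)$ is the standard 3-sphere.

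Conversely, a projective plane of signature $(2,1)$ cuts $\Q$ in the standard 3-sphere, which corresponds to the Robinson congruence. This completes the proof.\qed

\end{document}
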